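\documentclass[leqno]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand\bF{\ensuremath{\mathbb{F}}}
\newcommand\bH{\ensuremath{\mathbb{H}}}
\newcommand\bZ{\ensuremath{\mathbb{Z}}}
\newcommand\cE{\ensuremath{\mathcal{E}}}
\newcommand\cK{\ensuremath{\mathcal{K}}}
\newcommand\cL{\ensuremath{\mathcal{L}}}
\newcommand\cN{\ensuremath{\mathcal{N}}}
\newcommand\cO{\ensuremath{\mathcal{O}}}
\newcommand\cP{\ensuremath{\mathcal{P}}}
\newcommand\cT{\ensuremath{\mathcal{T}}}
\newcommand\cV{\ensuremath{\mathcal{V}}}
\newcommand\dg{\ensuremath{\mathfrak{d}}}
\newcommand\ve{\ensuremath{\varepsilon}}
\newcommand\case[1]{{\ensuremath{{\mathrm(}{\mathit{#1\/}}{\mathrm)}}}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

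\theoremstyle{remark}
\newtheorem{rems}[theorem]{Remarks}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}

\title[Number of points of bounded order]{On the number of points of bounded order on a curve in its jacobian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Algebraic curves, Jacobians, Torsion points, Positive characteristic}
\subjclass{14H40, 14G17, 11G20}

\begin{document}

\begin{abstract}
We prove that a curve of genus $g\geq 5$, embedded in its jacobian in any characteristic, contains $O_g(N^2)$ torsion points of order at most $N$. This is best possible, and is the order of magnitude of Boxall's bound for a single order $N$. For every $g\geq 2$ and almost all $N$, the exponent $2$ in Boxall's bound can be replaced by any number greater than $(4g+2)/(5g-2)$. We also show that the division polynomials on which that bound depends vanish for only $O_g((\log N)^{g-1})$ indices up to $N$, the exponent again being optimal.
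\end{abstract}

\maketitle

\section{Introduction}

Throughout, $k$ is an algebraically closed field of characteristic $p\geq 0$ and $X$ is a smooth projective connected curve over $k$ of genus $g\geq 2$. We choose a point $\infty\in X$ and regard $X$ as a curve in its jacobian $J$ by means of $\xi\mapsto[\xi]-[\infty]$. The points of $J$ killed by $N$ form the group $J[N]$, and those of order exactly $N$ the set $J[N]^*$. We put $\tilde J[N]=J[N]-J[2]$ and $\Theta=\{\xi_1+\cdots+\xi_{g-1}\mid \xi_i\in X\}$. Our starting point is the following result \cite[Theorem~1.2]{Bo23}, in which $\varDelta_N$ is, up to sign, one of Cantor's division polynomials \cite{Ca94}.

\begin{theorem}[Boxall]\label{th:boxall}
Suppose that $X$ is hyperelliptic, that $\infty$ is a Weierstrass point and that $N\geq 2g+1$. If $\varDelta_N\neq 0$, as is the case when $p=0$ or $p>N$, then
\begin{equation}\label{eq:boxall}
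\sharp\,(X\cap\tilde J[N])\leq\begin{cases}(N+2)(N-2g)&\text{if $N$ is even},\\ (N+1)(N-2g+1)&\text{if $N$ is odd}.\end{cases}
\end{equation}
\end{theorem}

The vanishing of $\varDelta_N$ is equivalent to $(N-g+1)X\subseteq\Theta$ \cite[Remark~1.6]{Bo23}. Boxall \cite{Bo22} later treated arbitrary curves and base points: if $N\geq 2g-1$ and $(N-g+1)X\not\subseteq-\Theta$, then
\begin{equation}\label{eq:boxall2}
\sharp\,(X\cap J[N])\leq (3-\tfrac1g)N^2+(8-\tfrac1g)N+4g.
\end{equation}
Without any hypothesis, the method of Coleman, Kaskel and Ribet \cite{CoKaRi99} gives the bound $g(N+1)^2$ for $N\geq 4$ \cite[Proposition~1.1]{Bo23}.

The inequality \eqref{eq:boxall} cannot be improved for all $N$, since it can be an equality even when $p>N$ (Example~\ref{ex:equality}). Adding the above bounds shows that $X$ has $O_g(N^3)$ points of order at most $N$. Our main result is that, once $g\geq 5$, the quadratic bound holds for all these orders taken together. Here and below, implied constants depend only on $g$ unless otherwise indicated. In particular they do not depend on $X$, $\infty$ or $p$.

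\begin{theorem}\label{th:main} Let $N\geq 2$.

\case{a} If $g\geq 5$, then
\begin{equation*}
\sum_{n=1}^N\sharp\,(X\cap J[n])\ll N^2.
\end{equation*}
In particular, $X$ contains $O(N^2)$ torsion points of order at most $N$.

\case{b} If $g=2$, $3$ or $4$, the same sum is $O(N^{\alpha}(\log N)^{10})$, where $\alpha=\frac94$, $\frac{27}{13}$ or $2$ respectively.
\end{theorem}

In every genus there is a curve with at least $N^2$ points of order at most $N$ for infinitely many $N$ (Example~\ref{ex:maximal}), so \case{a} is optimal up to the constant. We deduce Theorem~\ref{th:main} from a bound on the number of orders that contribute many points. Put
\begin{equation*}
\sigma=\frac13+\frac{g}{2(g-1)}=\frac{5g-2}{6g-6},
\end{equation*}
and note that $\sigma<1$ exactly when $g\geq 5$.

\begin{theorem}\label{th:dist}
For all positive integers $N$ and $H$, the number of positive integers $n\leq N$ such that $\sharp\,(X\cap J[n]^*)\geq N^2/H$ is $O(H^{\sigma}(\log 2H)^{2g+1})$.
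\end{theorem}

This lowers the exponent in Theorem~\ref{th:boxall} for almost all orders, in every genus and every characteristic.

\begin{cor}\label{cor:almostall}
Let $0<\ve<1$ and $\beta=(4g+2)/(5g-2)$. Then
\begin{equation*}
\sharp\,(X\cap J[n])\leq n^{\beta+\ve}
\end{equation*}
for all but $O_{g,\ve}(N^{1-\ve/2})$ of the positive integers $n\leq N$.
\end{cor}

For $g=2$, $3$, $4$, $5$ the values of $\beta$ are $\frac54$, $\frac{14}{13}$, $1$, $\frac{22}{23}$, and $\beta$ decreases to $\frac45$ as $g$ grows. The method also measures how often the hypothesis of Theorem~\ref{th:boxall} can fail.

\begin{theorem}\label{th:vanish}
Let $N\geq 2$. There are $O((\log N)^{g-1})$ positive integers $n\leq N$ such that $nX\subseteq\Theta$ or $nX\subseteq-\Theta$.
\end{theorem}

Thus, whatever the characteristic, the explicit bounds \eqref{eq:boxall} and \eqref{eq:boxall2} hold, for the curves to which they refer, for all but $O((\log N)^{g-1})$ orders up to $N$. The exponent $g-1$ in Theorem~\ref{th:vanish} cannot be lowered (Example~\ref{ex:weird}).

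\begin{rems}
\case{a} We expect Theorem~\ref{th:main}~\case{a} to hold for all $g\geq 2$, but have not been able to prove it for $g\leq 4$. Our constants are effective, but we have not computed them. For an individual $N$, \eqref{eq:boxall} may well be better than what they give.

\case{b} When $p=0$, the curve has at most $3.2\cdot 10^{11}g^{17/3}$ torsion points in all, by Yu, Yuan and Zhou \cite{YuYuZh26}. For non-isotrivial curves over function fields of any characteristic, Looper, Silverman and Wilms \cite{LoSiWi21} obtain $16g^2+32g+124$. The case of interest in Theorem~\ref{th:main} is therefore that of curves over $\overline{\bF}_p$, all of whose points are torsion. There we know of no published bound better than $O(N^3)$. Points of bounded order on subvarieties of tori have been counted by Schefer \cite{Sc22}.

\case{c} The inclusions in Theorem~\ref{th:vanish} correspond to the \emph{weird} line bundles of Neeman \cite{Ne84} (see \cite{Bo22}). For a fixed curve over a finite field, such questions fall within the scope of the structure theory of Moosa and Scanlon \cite{MoSc04}. We do not use that theory, and our bound is uniform in $X$ and $p$.
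\end{rems}

The proof of Theorem~\ref{th:dist} has two parts, both carried out on $X\times J$. In \S~\ref{sec:aux} we suppose that the orders close to $n$ contribute many points, and we construct a hypersurface of unexpectedly small bidegree containing the graph of $n:X\to J$. This is a version of Stepanov's method, which was used for related problems on the multiplicative group by Heath-Brown and Konyagin \cite{HBKo00}; compare also the wronskian arguments of Corvaja and Zannier \cite{CoZa13}. That one function can detect several neighbouring orders is already visible in \cite[Proposition~1.5]{Bo23}, where there are at most $2g-1$ of them. Here their number may be a power of $N$.

At this stage one would normally prove that no such hypersurface exists. In positive characteristic this is false, because of Frobenius. We show instead, in \S~\ref{sec:gap}, that it exists for few values of $n$. The argument is a gap principle in the spirit of Mumford \cite{Mu65}, applied to subvarieties rather than to points. As in zero estimates on algebraic groups \cite{Ph86}, the subvarieties come from a decreasing chain of base loci whose dimension can drop only boundedly often. This argument uses no derivations and is insensitive to $p$. The geometric preliminaries are in \S~\ref{sec:systems} and the examples in \S~\ref{sec:examples}. An interpolation lemma is proved in the Appendix.

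\subsection{Some notation and terminology} The letters $b$, $D$, $H$, $N$ and $\tau$ always denote positive integers. If $\tau$ is a power of $2$ (possibly $1$), a \emph{dyadic interval of length $\tau$} is a set $\{j\tau+1,\dots,(j+1)\tau\}$ with $j\in\bZ$. Subvarieties are closed, reduced and irreducible. We write $\deg_{\cL}Y$ for the intersection number $(\cL^{\dim Y}\cdot Y)$, and $\omega$ for the canonical bundle of $X$. Standard facts about line bundles on abelian varieties are taken from \cite{Mu70}.

\section{Linear systems on $X\times J$}\label{sec:systems}

\subsection{Line bundles and base loci} Let $\Lambda=\cO_J(2\Theta+2(-1)^*\Theta)$. It is symmetric, very ample and algebraically equivalent to $\cO_J(4\Theta)$. Its restriction $\Lambda_X$ to $X$ has degree $4g$, and the pull-back of $\Lambda$ by $m:X\to J$ is $\Lambda_X^{m^2}$. A hyperplane section of $J$ passing through $0$ and not containing $nX$ therefore gives the crude bound
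\begin{equation}\label{eq:crude}
\sharp\,(X\cap J[n])\leq 4gn^2.
\end{equation}

Put $W=X\times J$ and $\Gamma=X\times\{0\}$, and let $\cL(a,a')=\Lambda_X^a\boxtimes\Lambda^{a'}$. This bundle is globally generated if $a,a'\geq 0$. If $a,a'\geq 1$, it is very ample, it has no higher cohomology, and its space of sections has dimension $(4ga-g+1)(4a')^g$.

For $n\in\bZ$, let $t_n$ be the automorphism $(\xi,z)\mapsto(\xi,z+n\xi)$ of $W$. It carries $\Gamma$ to the graph of $n:X\to J$. Since $\Lambda$ is symmetric, the theorem of the cube gives
\begin{equation}\label{eq:cube}
t_m^*\cL(0,1)\otimes t_{-m}^*\cL(0,1)\simeq\cL(2m^2,2).
\end{equation}
We define $\cL_{n,\tau}=t_n^*\cL(\tau^2,1)$. Then
\begin{equation}\label{eq:basic}
\dim H^0(W,\cL_{n,\tau}^b)\geq b^{g+1}\tau^2,\qquad \deg_{\cL^b_{n,\tau}}\Gamma=4gb(\tau^2+n^2).
\end{equation}

\begin{defn}
Let $B_n(\tau,b)\subseteq W$ be the set of common zeros of those sections of $\cL_{n,\tau}^b$ that vanish on $\Gamma$. Let $e_n(\tau,b)$ be the largest dimension of an irreducible component of $B_n(\tau,b)$ containing $\Gamma$.
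\end{defn}

Thus $1\leq e_n(\tau,b)\leq g+1$, and $e_n(\tau,b)\leq g$ if and only if some non-zero section of $\cL_{n,\tau}^b$ vanishes on $\Gamma$.

\begin{lemma}\label{lem:shift}
\case{a} If $\tau\leq\tau'$ and $b\leq b'$, then $B_n(\tau',b')\subseteq B_n(\tau,b)$, and so $e_n(\tau',b')\leq e_n(\tau,b)$.

\case{b} If $|n-n'|\leq\tau$, then $B_{n'}(\tau,3b)\subseteq B_n(\tau,b)$.
\end{lemma}

\begin{proof}
A section vanishing on $\Gamma$ still does so after multiplication by any other section. It is therefore enough to check, in each case, that the quotient of the two line bundles is globally generated. In \case{a} the quotient is $t_n^*\cL(b'\tau'^2-b\tau^2,b'-b)$. In \case{b}, putting $m=n-n'$ and using \eqref{eq:cube}, we find that it is the $b^{\text{th}}$ power of
\begin{equation*}
t_{n'}^*\big(\cL(2\tau^2-2m^2,1)\otimes t_{-m}^*\cL(0,1)\big).\qedhere
\end{equation*}
\end{proof}

\subsection{Degrees of subvarieties} The next lemma says that a proper subvariety of $W$ containing $\Gamma$ cannot have small degree for two distant values of $n$.

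\begin{lemma}\label{lem:degree}
Let $Y\supseteq\Gamma$ be a subvariety of $W$ of dimension $e$.

\case{a} There are an integer $u_Y\geq 1$ and a function $h_Y:\bZ\to\bZ_{\geq 0}$ such that, for all $n$, $\tau$ and $b$,
\begin{equation*}
\deg_{\cL_{n,\tau}^b}Y=b^e\,(u_Y\tau^2+h_Y(n)).
\end{equation*}
Moreover $u_W\ll 1$ and $h_W=0$.

\case{b} If $e\leq g$, then for all integers $n$ and $n'$ we have
\begin{equation*}
(n-n')^2\leq 1+4g\max(h_Y(n),h_Y(n'))/u_Y.
\end{equation*}
\end{lemma}

\begin{proof}
We compute modulo numerical equivalence. Let $f$ be the class of a fibre of $W\to X$, let $\theta$ be the class of $X\times\Theta$, and let $\lambda=4\theta$ be that of $\cL(0,1)$. By the theorem of the cube,
\begin{equation*}
t_n^*\lambda=\lambda+4n\gamma+4gn^2f,
\end{equation*}
where $\gamma$ is, up to sign, the class of the normalized Poincar\'e bundle on $X\times J$. We have the classical relations $f^2=f\gamma=0$ and $\gamma^2=-2f\theta$; see \cite[Chapter~VIII, \S~2]{ACGH85}.\footnote{The computation there uses only the K\"unneth formula and the identification of the principal polarization with the cup product on $H^1(X)$. It holds verbatim in $\ell$-adic cohomology.}

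\case{a} The class of $\cL_{n,\tau}$ is $4g\tau^2f+t_n^*\lambda$, so the formula holds with
\begin{equation*}
u_Y=4ge\,(f\lambda^{e-1}\cdot Y),\qquad h_Y(n)=((t_n^*\lambda)^e\cdot Y).
\end{equation*}
Here $u_Y\geq 1$ because $Y$ dominates $X$ and $\lambda$ is ample on the fibres, and $h_Y(n)\geq 0$ because $t_n^*\lambda$ is nef. Finally $u_W=4g(g+1)4^gg!$, and $h_W=0$ since $\lambda^{g+1}=0$.

\case{b} The relations above give
\begin{equation*}
(t_n^*\lambda)^e=\lambda^e+4en\,\gamma\lambda^{e-1}+4e(g+1-e)n^2\,f\lambda^{e-1}.
\end{equation*}
Hence $h_Y$ is a quadratic polynomial with leading coefficient $(g+1-e)u_Y/g\geq u_Y/g$. Suppose that $n<n'$ and let $m=\lfloor(n+n')/2\rfloor$. Then
\begin{equation*}
0\leq h_Y(m)\leq\max(h_Y(n),h_Y(n'))-\frac{u_Y}{g}(m-n)(n'-m),
\end{equation*}
while $4(m-n)(n'-m)\geq(n'-n)^2-1$.
\end{proof}

\subsection{Components of the base loci} We need the following variant of an interpolation estimate of Chardin and Philippon \cite{ChPh99}. A proof is given in \S~\ref{sec:appendix}.

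\begin{lemma}\label{lem:interp}
Let $\cL=\cL_{n,\tau}^b$, and let $Z_1,\dots,Z_r$ be distinct irreducible components, all of the same dimension, of the common zero set of a family of sections of $\cL$. Then the restriction of $H^0(W,\cL^{g+2})$ to $Z_1\cup\dots\cup Z_r$ has dimension at least $\sum_i\deg_{\cL}Z_i$.
\end{lemma}

\begin{lemma}\label{lem:stable}
Let $\cL=\cL_{n,\tau}^b$. Let $Z_1,\dots,Z_r$ be distinct irreducible components of $B_n(\tau,b)$ of the same dimension, such that $\Gamma\subseteq Z_i\subseteq B_n(\tau,(g+2)b)$ for all $i$. Then
\begin{equation*}
\sum_{i=1}^r\deg_{\cL}Z_i\ll\deg_{\cL}Y
\end{equation*}
for every subvariety $Y\supseteq\Gamma$. In particular $r\ll 1$.
\end{lemma}

\begin{proof}
A section of $\cL^{g+2}$ vanishing on $Y$ vanishes on $\Gamma$, and hence on every $Z_i$. By Lemma~\ref{lem:interp}, $\sum_i\deg_{\cL}Z_i$ is therefore at most the dimension of the restriction of $H^0(W,\cL^{g+2})$ to $Y$. The degree of a projective variety exceeds its codimension in its linear span, so this dimension is at most $(g+2)^{\dim Y}\deg_{\cL}Y+\dim Y$. For the last assertion, take for $Y$ a $Z_i$ of least degree.
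\end{proof}

\section{A gap principle}\label{sec:gap}

In this section $b$ is fixed and $c=3(g+2)$. Define
\begin{equation*}
\rho_n(\tau)=\tau^{-2}\min_Y\deg_{\cL_{n,\tau}^b}Y=\min_Y\, b^{\dim Y}\big(u_Y+h_Y(n)\tau^{-2}\big),
\end{equation*}
the minimum being over all subvarieties $Y$ of $W$ containing $\Gamma$, including $W$ itself. By Lemma~\ref{lem:degree}~\case{a}, $\rho_n(\tau)$ is a non-increasing function of $\tau$, and
\begin{equation}\label{eq:rho}
b\leq\rho_n(\tau)\ll b^{g+1}.
\end{equation}

\subsection{Passing from one scale to another} As long as the dimension of the base locus does not change, the number of intervals that can be occupied is controlled by the decrease of $\rho_n$.

\begin{lemma}\label{lem:step}
Let $\tau\leq\tau'$ be powers of $2$, let $b\leq b'\leq c^gb$, and let $\rho,\rho'>0$. Let $\cK$ be a subset of a dyadic interval of length $\tau'$ such that, for all $n\in\cK$,
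\begin{equation*}
e_n(\tau,b')=e_n(\tau',cb')\leq g,\qquad \rho_n(\tau)\leq\rho,\qquad\rho_n(\tau')\geq\rho'.
\end{equation*}
Then $\cK$ meets $O(\sqrt{\rho/\rho'})$ dyadic intervals of length $\tau$.
\end{lemma}

\begin{proof}
We may assume that $\cK$ is not empty, so that $\rho\geq\rho'$. After dividing $\cK$ into at most $g$ parts, we may also assume that $e=e_n(\tau,b')$ does not depend on $n\in\cK$. For each $n\in\cK$, choose a component $Z_n\supseteq\Gamma$ of $B_n(\tau',cb')$ of dimension $e$.

Let $n,n_0\in\cK$. By Lemma~\ref{lem:shift},
\begin{equation*}
Z_n\subseteq B_{n_0}(\tau',(g+2)b')\subseteq B_{n_0}(\tau',b')\subseteq B_{n_0}(\tau,b').
\end{equation*}
Since $e_{n_0}(\tau,b')=e$, it follows that $Z_n$ is a component of both $B_{n_0}(\tau',b')$ and $B_{n_0}(\tau,b')$. We draw two consequences from Lemma~\ref{lem:stable}.

First, fixing $n_0$ and applying that lemma to $\cL_{n_0,\tau'}^{b'}$, we see that there are only $O(1)$ distinct varieties among the $Z_n$. We may thus assume that they are all equal to the same $Z$.

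Secondly, take $n_0=n$. As $Z\subseteq B_n(\tau,(g+2)b')$, the lemma applies to $\cL_{n,\tau}^{b'}$. Replacing $b'$ by $b$ changes degrees by bounded factors, so we obtain $\deg_{\cL_{n,\tau}^b}Z\ll\tau^2\rho_n(\tau)$. Hence
\begin{equation}\label{eq:upper}
b^eh_Z(n)\ll\tau^2\rho\qquad(n\in\cK).
\end{equation}
On the other hand, the definition of $\rho_n(\tau')$ gives
\begin{equation}\label{eq:lower}
b^e\big(u_Z+h_Z(n)\tau'^{-2}\big)\geq\rho'\qquad(n\in\cK).
\end{equation}

If $b^eu_Z\geq\rho'/2$, then \eqref{eq:upper} and Lemma~\ref{lem:degree}~\case{b} show that $(n-n')^2\ll\tau^2\rho/\rho'$ for all $n,n'\in\cK$. If not, \eqref{eq:lower} gives $b^eh_Z(n)\geq\tau'^2\rho'/2$, and then $\tau'^2\ll\tau^2\rho/\rho'$ by \eqref{eq:upper}. In both cases $\cK$ has diameter $O(\tau\sqrt{\rho/\rho'})$.
\end{proof}

\subsection{Hypersurfaces through the graphs} We now combine the scales.

\begin{prop}\label{prop:gap}
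Let $\tau_0\leq N$ be a power of $2$, and let $\cK\subseteq\{1,\dots,N\}$ be such that $e_n(\tau_0,b)\leq g$ for all $n\in\cK$. Let $\cT$ be a finite set of powers of $2$ with the following property: if $\tau\notin\cT$ is a power of $2$ with $2\leq\tau<N$, then
\begin{equation*}
B_n(\tau/2,c^ib)=B_n(\tau,c^ib)\qquad(n\in\cK,\ 1\leq i\leq g).
\end{equation*}
Then the number of dyadic intervals of length $\tau_0$ that meet $\cK$ is
\begin{equation*}
O\big(b^{g/2}(\log 2b)^{g+1}(2+\sharp\,\cT)^{g-1}\big).
\end{equation*}
\end{prop}

\begin{proof}
Put $b_i=c^ib$, and let $\tau_\infty$ be the least power of $2$ that is at least $N$. To each $n\in\cK$ we attach a sequence $\tau_0\leq\tau_1\leq\dots\leq\tau_g$ as follows. Given $\tau_i$, let $\tau_{i+1}$ be the least power of $2$, say $\tau\geq\tau_i$, for which either $\tau=\tau_\infty$ or $e_n(\tau,b_{i+1})<e_n(\tau_i,b_i)$. The numbers $e_n(\tau_i,b_i)$ lie between $1$ and $g$, so they cannot decrease $g$ times. Therefore $\tau_g=\tau_\infty$.

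If $\tau_{i+1}>\tau_i$, then minimality and Lemma~\ref{lem:shift}~\case{a} give
\begin{equation}\label{eq:same}
e_n(\tau_{i+1}/2,b_{i+1})=e_n(\tau_i,b_i)\leq g.
\end{equation}
If moreover $\tau_{i+1}<\tau_\infty$, then $B_n(\tau_{i+1}/2,b_{i+1})\neq B_n(\tau_{i+1},b_{i+1})$, so that $\tau_{i+1}\in\cT$. Thus every $\tau_i$ belongs to $\cT\cup\{\tau_0,\tau_\infty\}$.

For $0\leq i\leq g$, let $r_i$ be the power of $2$ with $r_i\leq\rho_n(\tau_i)<2r_i$. Call $(\tau_1,\dots,\tau_{g-1},r_0,\dots,r_g)$ the \emph{type} of $n$. By \eqref{eq:rho}, the number of types is $O((2+\sharp\,\cT)^{g-1}(\log 2b)^{g+1})$. It remains to show that the set $\cK'$ of elements of $\cK$ of a given type meets $O(b^{g/2})$ dyadic intervals of length $\tau_0$.

Let $0\leq i<g$ and let $I$ be a dyadic interval of length $\tau_{i+1}$. We claim that $\cK'\cap I$ meets $O(\sqrt{r_i/r_{i+1}})$ dyadic intervals of length $\tau_i$. This is clear if $\tau_{i+1}=\tau_i$. Otherwise, \eqref{eq:same} allows us to apply Lemma~\ref{lem:step} to the part of $\cK'$ in each half of $I$, with
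\begin{equation*}
\tau=\tau_i,\quad\tau'=\tau_{i+1}/2,\quad b'=b_i,\quad\rho=2r_i,\quad\rho'=r_{i+1},
\end{equation*}
and the claim follows. Since $\cK'$ lies in a single dyadic interval of length $\tau_g$, it meets
\begin{equation*}
O\Big(\prod_{i=0}^{g-1}\sqrt{r_i/r_{i+1}}\Big)=O\big(\sqrt{r_0/r_g}\big)
\end{equation*}
dyadic intervals of length $\tau_0$. By \eqref{eq:rho}, this is $O(b^{g/2})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:vanish}]
The bundle $\Lambda$ has a non-zero section vanishing on $\Theta\cup(-\Theta)$. Its product with a non-zero section of $\Lambda_X$ is a section $F$ of $\cL(1,1)$. If $nX$ lies in $\Theta$ or in $-\Theta$, then $t_n^*F$ vanishes on $\Gamma$, so $e_n(1,1)\leq g$. We now apply Proposition~\ref{prop:gap} with $b=\tau_0=1$, taking for $\cT$ the set of all powers of $2$ less than $N$.
\end{proof}

\section{Torsion points and auxiliary sections}\label{sec:aux}

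\subsection{Contact along the diagonal} Let $\dg$ be the diagonal of $X\times X$. Its conormal bundle is $\omega$. For $m\geq 1$ define
\begin{equation*}
\phi_m:X\times X\to W,\qquad\phi_m(\xi,\eta)=(\xi,-m\eta).
\end{equation*}
We say that a section $F$ of a line bundle on $W$ has \emph{$m$-contact $D$} if $\phi_m^*F$ vanishes to order at least $D$ along $\dg$. Since $t_n\phi_m(\xi,\xi)=(\xi,(n-m)\xi)$, we have
\begin{equation}\label{eq:diag}
\deg\big(\phi_m^*\cL_{n,\tau}^b|_{\dg}\big)=4gb\big(\tau^2+(n-m)^2\big).
\end{equation}
The link with torsion points is that, if $\eta\in X\cap J[m]$, then $\phi_m$ maps $X\times\{\eta\}$ isomorphically onto $\Gamma$.

\begin{lemma}\label{lem:contact}
Let $m,n\geq 1$ and let $F\in H^0(W,\cL_{n,\tau}^b)$.

\case{a} If $|n-m|\leq\tau$ and $D\geq 8gb\tau^2$, then having $m$-contact $D$ imposes at most $2gD^2$ linear conditions on $F$.

\case{b} If $F$ has $m$-contact $D$, then $F|_\Gamma$ vanishes to order at least $D$ at $(\eta,0)$ for every $\eta\in X\cap J[m]$.

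\case{c} If $F$ vanishes on $\Gamma$ and $\sharp\,(X\cap J[n])>4gb\tau^2+2gD$, then $F$ has $n$-contact $D$.
\end{lemma}

\begin{proof}
\case{a} Let $0\leq j<D$. If $\phi_m^*F$ vanishes to order at least $j$ along $\dg$, the obstruction to its vanishing to order $j+1$ is a section of $\phi_m^*\cL_{n,\tau}^b|_{\dg}\otimes\omega^j$. By \eqref{eq:diag}, this bundle has degree at most $D+(2g-2)j<2gD$. Its space of sections therefore has dimension at most $2gD$, and we sum over $j$.

\case{b} Restrict $\phi_m^*F$ to $X\times\{\eta\}$, which meets $\dg$ at $(\eta,\eta)$.

\case{c} Let $S=X\cap J[n]$. Then $\phi_n^*F$ vanishes on $X\times S$. If its order along $\dg$ were $j<D$, its divisor would be $j\dg+X\times S+E$, with $E$ effective and not containing $\dg$. By \eqref{eq:diag} we would have
\begin{equation*}
0\leq(E\cdot\dg)=4gb\tau^2+(2g-2)j-\sharp\,S,
\end{equation*}
contrary to the hypothesis.
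\end{proof}

\subsection{Construction of a hypersurface} In this subsection and the next, we fix $N$ and $H$ with $4H\leq N^2$, and we put
\begin{equation*}
\cN=\{n\mid 1\leq n\leq N,\ \sharp\,(X\cap J[n]^*)\geq N^2/H\}.
\end{equation*}
For $n\in\cN$, let $\tau(n)$ be the least power of $2$, say $\tau$, such that the dyadic interval $I$ of length $\tau$ containing $n$ satisfies $\tau^2\,\sharp\,(I\cap\cN)\geq H$. Since $1\leq\sharp\,(I\cap\cN)\leq\tau$, we have
\begin{equation}\label{eq:taun}
H^{1/3}\leq\tau(n)\leq 2H^{1/2}\leq N.
\end{equation}

\begin{prop}\label{prop:aux}
\case{a} A dyadic interval of length $\tau$ contains at most $8H^{1/3}$ integers $n\in\cN$ with $\tau(n)=\tau$.

\case{b} If $b^{g-1}\geq 1000g^3H$, then $e_n(\tau(n),b)\leq g$ for all $n\in\cN$.
\end{prop}

\begin{proof}
\case{a} We may assume that $\tau\geq 2$. If one half of the interval contains such an $n$, then by the minimality of $\tau(n)$ that half contains fewer than $4H/\tau^2$ elements of $\cN$. By \eqref{eq:taun}, $4H/\tau^2\leq 4H^{1/3}$.

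\case{b} Write $\tau=\tau(n)$ and put $\ell=\lceil H/\tau^2\rceil$ and $D=9gb\tau^2$. By \eqref{eq:taun}, $\ell\leq 5H/\tau^2$. By the definition of $\tau(n)$, there are distinct $m_1,\dots,m_\ell\in\cN$ with $|n-m_i|\leq\tau$. We require a section of $\cL_{n,\tau}^b$ to have $m_i$-contact $D$ for every $i$. By Lemma~\ref{lem:contact}~\case{a}, the number of linear conditions is at most
\begin{equation*}
2g\ell D^2\leq 810g^3Hb^2\tau^2<b^{g+1}\tau^2.
\end{equation*}
So, by \eqref{eq:basic}, there is a non-zero solution $F$.

The sets $X\cap J[m_i]^*$ are disjoint. By Lemma~\ref{lem:contact}~\case{b}, the number of zeros of $F|_\Gamma$, counted with multiplicity, is thus at least
\begin{equation*}
D\ell N^2/H\geq 9gbN^2>4gb(\tau^2+n^2).
\end{equation*}
This exceeds the degree in \eqref{eq:basic}, so $F$ vanishes on $\Gamma$.
\end{proof}

\subsection{Constancy of the base locus} Taking for $\cT$ all the powers of $2$ below $N$ in Proposition~\ref{prop:gap} would cost a power of $\log N$. The next result allows us to replace $\log N$ by $\log 2H$.

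\begin{prop}\label{prop:constant}
Let $n\in\cN$, let $b\geq 1$ be arbitrary and put $D=9gbH$. Then $B_n(\tau,b)$ is independent of $\tau$ in the range $D\leq\tau\leq N/D$.
\end{prop}

\begin{proof}
Let $\tau$ be in this range and put $a=b\tau^2$, so that $a\geq D^2$. We have
\begin{equation*}
DN^2/H>4gb(\tau^2+n^2)\qquad\text{and}\qquad 4ga+2gD\leq 6ga<N^2/H.
\end{equation*}
By Lemma~\ref{lem:contact}~\case{b} and \case{c}, a section of $\cL_{n,\tau}^b$ therefore vanishes on $\Gamma$ if and only if it has $n$-contact $D$.

Let $\cV$ be the direct image of $t_n^*\cL(0,b)$ under $W\to X$. It is a trivial vector bundle, because $t_n$ is an automorphism over $X$. Let $\cP$ be the direct image, under the first projection of $X\times X$, of the restriction of $\phi_n^*t_n^*\cL(0,b)$ to the divisor $D\dg$. Since $\phi_n$ commutes with the first projections, it induces an $\cO_X$-linear map $\cV\to\cP$. The kernel $\cE$ of this map does not depend on $\tau$. By the first paragraph, the sections of $\cL_{n,\tau}^b$ vanishing on $\Gamma$ are exactly the elements of
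\begin{equation*}
H^0(X,\cE\otimes\Lambda_X^a)\subseteq H^0(X,\cV\otimes\Lambda_X^a)=H^0(W,\cL_{n,\tau}^b).
\end{equation*}
It suffices to show that $\cE\otimes\Lambda_X^a$ is globally generated. Indeed, for each $\xi\in X$, the fibre of $B_n(\tau,b)$ over $\xi$ is then the common zero set of the image of $\cE\otimes k(\xi)$ in $\cV\otimes k(\xi)$, and this does not depend on $\tau$.

The bundle $\phi_n^*t_n^*\cL(0,b)$ is trivial on $\dg$, so $\cP$ has a filtration with quotients $\omega^j$, $0\leq j<D$. Every subsheaf of $\cP$ thus has degree at most $gD^2$, whence $\deg\cE\geq-gD^2$. Every subsheaf of $\cE$ lies in $\cV$ and so has degree at most $0$. It follows that every invertible quotient of $\cE$ has degree at least $-gD^2$. For $\xi\in X$, the bundle $\omega\otimes\Lambda_X^{-a}(\xi)$ has degree $2g-1-4ga<-gD^2$, so it receives no non-zero map from $\cE$. By Serre duality, $H^1(X,\cE\otimes\Lambda_X^a(-\xi))=0$ for all $\xi$, and this gives global generation.
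\end{proof}

\subsection{Proofs of Theorems~\ref{th:dist} and \ref{th:main} and of Corollary~\ref{cor:almostall}}

\begin{proof}[Proof of Theorem~\ref{th:dist}]
If $4H>N^2$, then $N\leq 2H^\sigma$ and there is nothing to prove. Otherwise define $\cN$ as above and put
\begin{equation*}
b=\big\lceil(1000g^3H)^{1/(g-1)}\big\rceil,\qquad D=9gc^gbH.
\end{equation*}
Let $\cT$ be the set of powers of $2$, say $\tau$, such that $\tau<2D$ or $N/D<\tau<N$. Then $\sharp\,\cT\ll\log 2H$.

Fix a power of $2$, say $\tau_0$, in the range \eqref{eq:taun}, and let $\cK=\{n\in\cN\mid\tau(n)=\tau_0\}$. By Proposition~\ref{prop:aux}~\case{b}, and by Proposition~\ref{prop:constant} applied with $c^ib$ in place of $b$, the hypotheses of Proposition~\ref{prop:gap} hold. So $\cK$ meets $O(b^{g/2}(\log 2H)^{2g})$ dyadic intervals of length $\tau_0$. By Proposition~\ref{prop:aux}~\case{a}, each of them contains at most $8H^{1/3}$ elements of $\cK$. There are $O(\log 2H)$ choices of $\tau_0$, and therefore
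\begin{equation*}
\sharp\,\cN\ll H^{1/3}b^{g/2}(\log 2H)^{2g+1}\ll H^\sigma(\log 2H)^{2g+1}.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Write $M_n=\sharp\,(X\cap J[n]^*)$ and $T(N)=\sum_{n\leq N}M_n$. The integers $n\leq N$ with $M_n<N^{2-1/\sigma}$ contribute at most $N^{3-1/\sigma}$ to $T(N)$. For any other $n\leq N$, let $H$ be the least power of $2$ with $M_n\geq N^2/H$. Then $H\leq 2N^{1/\sigma}$. We also have $M_n\leq 4gN^2/H$, by minimality if $H>1$ and by \eqref{eq:crude} if $H=1$. Theorem~\ref{th:dist} now gives
\begin{equation*}
T(N)\ll N^{3-1/\sigma}+N^2\sum_HH^{\sigma-1}(\log 2H)^{2g+1},
\end{equation*}
where $H$ runs over the powers of $2$ up to $2N^{1/\sigma}$.

If $g\geq 5$, then $\sigma<1$, the sum over $H$ is bounded, and $T(N)\ll N^2$. If $g\leq 4$, then $\sigma\geq 1$ and $2g+2\leq 10$, so $T(N)\ll N^{3-1/\sigma}(\log 2N)^{10}$. In this case $3-1/\sigma=9g/(5g-2)=\alpha$. Finally,
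\begin{equation*}
\sum_{n=1}^N\sharp\,(X\cap J[n])=\sum_{d=1}^NT(\lfloor N/d\rfloor),
\end{equation*}
and the theorem follows from the convergence of $\sum d^{-2}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:almostall}]
In this proof the constants may depend on $\ve$. It is enough to count the exceptions $n$ with $N/2<n\leq N$, for $N\geq 2$. Such an $n$ has $O(N^{\ve/10})$ divisors. One of them, say $m$, thus satisfies $\sharp\,(X\cap J[m]^*)\geq M$, where $M$ is a fixed positive multiple of $N^{\beta+9\ve/10}$.

Let $N'\leq 2N$ be a power of $2$, and consider the possible $m$ with $N'/2<m\leq N'$. By \eqref{eq:crude} there are none unless $M\leq 4gN'^2$. In that case Theorem~\ref{th:dist}, with $H=\lceil N'^2/M\rceil$, shows that there are $O((N'^2/M)^\sigma(\log N)^{2g+1})$ of them. Each has at most $2N/N'$ multiples up to $N$. Since $2\sigma>1$, summing over $N'$ gives $O((N^2/M)^\sigma(\log N)^{2g+1})$ exceptions. This is $O(N^{1-\ve/2})$, because $(2-\beta)\sigma=1$ and $\sigma>\frac56$.
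\end{proof}

\section{Examples}\label{sec:examples}

Let $g\geq 2$ be arbitrary, let $p\equiv-1\pmod{4g+2}$ be prime, and let $X$ be the curve $y^2=x^{2g+1}+1$ over $\overline{\bF}_p$, with base point its point at infinity. It is the image of the Hermitian curve $v^{p+1}=u^{p+1}+1$ under $(u,v)\mapsto(u^{(p+1)/(2g+1)},v^{(p+1)/2})$. The Frobenius endomorphism over $\bF_{p^2}$ acts as $-p$ on the jacobian of the Hermitian curve, and hence also on $J$. Closely related curves are used in \cite[\S~5]{Bo23} and \cite{Bo22}.

\begin{ex}\label{ex:maximal}
Let $q$ be an odd power of $p$ and let $N=q+1$. Frobenius over $\bF_{q^2}$ acts as $-q$, so $X\cap J[N]=X(\bF_{q^2})$. This set has $q^2+1+2gq>N^2$ elements. The exponent $2$ in Theorem~\ref{th:main} therefore cannot be lowered in any genus.
\end{ex}

\begin{ex}\label{ex:equality}
Let $N=p-1$. The set $X\cap J[N]$ consists of the points on which Frobenius over $\bF_{p^2}$ agrees with the hyperelliptic involution. These are the $p^2+1-2gp$ rational points of the quadratic twist of $X$ over $\bF_{p^2}$. Removing the $2g+2$ Weierstrass points, we find
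\begin{equation*}
\sharp\,(X\cap\tilde J[N])=(p+1)(p-1-2g)=(N+2)(N-2g).
\end{equation*}
So equality holds in \eqref{eq:boxall}, although $p>N$. In particular, Corollary~\ref{cor:almostall} must allow exceptions even under the hypothesis $p>N$.
\end{ex}

\begin{ex}\label{ex:weird}
For all $j\geq 0$, multiplication by $p^{2j}$ is a power of Frobenius, so $p^{2j}X=X$. Hence $nX\subseteq\Theta$ whenever $n$ is a sum of $g-1$ powers of $p^2$. For large $N$, the number of such $n\leq N$ is at least a positive constant, depending on $p$ and $g$, times $(\log N)^{g-1}$. The exponent in Theorem~\ref{th:vanish} is thus optimal.
\end{ex}

\section{Appendix: proof of Lemma~\ref{lem:interp}}\label{sec:appendix}

Let $B$ be the common zero set of the given sections, and let $e$ be the dimension of the $Z_i$. Since $\cL$ is very ample, $e$ general sections $G_1,\dots,G_e$ of $\cL$ cut out on $Z_1\cup\dots\cup Z_r$ a set $E$ of exactly $\sum_i\deg_{\cL}Z_i$ points, each lying on only one component of $B$. These are isolated points of $B\cap\{G_1=\dots=G_e=0\}$. We shall show that the sections of $\cL^{g+2}$ take arbitrary values on $E$, which will prove the lemma.

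Choose $g+1=\dim W$ general elements $F_0,\dots,F_g$ in the span of the given sections and the $G_j$. They have only finitely many common zeros outside $B\cap\{G_1=\dots=G_e=0\}$. Their common zero set is thus a disjoint union $E\cup E'$ with $E'$ closed. Let $K^\bullet$ be the Koszul complex of $F_0,\dots,F_g$ twisted by $\cL^{g+2}$, so that
\begin{equation*}
K^{-i}=\textstyle\bigwedge^i(k^{g+1})\otimes\cL^{g+2-i}\qquad(0\leq i\leq g+1).
\end{equation*}
Positive powers of $\cL$ have no higher cohomology. The natural map from $H^0(W,\cL^{g+2})$ to the hypercohomology group $\bH^0(W,K^\bullet)$ is therefore surjective.

The open sets $U=W-E'$ and $U'=W-E$ cover $W$, and $K^\bullet$ is exact on $U\cap U'$. By the Mayer--Vietoris sequence, $\bH^0(W,K^\bullet)\to\bH^0(U,K^\bullet)$ is surjective. On $U$, the cohomology sheaves of $K^\bullet$ are supported on the finite set $E$, so
\begin{equation*}
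\bH^0(U,K^\bullet)=\bigoplus_{w\in E}\cL^{g+2}_w\big/(F_0,\dots,F_g)\cL^{g+1}_w.
\end{equation*}
This space maps onto $\bigoplus_{w\in E}\cL^{g+2}\otimes k(w)$. The composite of the three surjections is evaluation at the points of $E$. \qed

\end{document}
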